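\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\coLip}{coLip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Separable Banach spaces which have $\ell_1$ as a Lipschitz quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 46B80. Secondary 46B20, 46B22.}
\keywords{Lipschitz quotient, nonseparable dual, Asplund space,
James tree space, type}

\begin{abstract}
A separable Banach space has $\ell_1$, or equivalently every separable
Banach space, as a Lipschitz quotient if and only if its dual is
nonseparable. In particular, $\ell_1$ is a Lipschitz quotient of the
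James tree space and of a space of type~$2$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The diagram below shows when a separable Banach space $X$ can be mapped
onto $C(\Delta)$, where $\Delta$ is the Cantor set, by each of three
kinds of quotient mapping. No vertical arrow can be reversed. The bottom
row is the subject of this paper.
\[
\begin{array}{ccc}
\begin{array}{c}
X\text{ contains asymptotically}\\ \text{isometric copies of }\ell_1
\end{array}
&\Longleftrightarrow&
X\xrightarrow{\ \text{isometric quotient}\ }C(\Delta)\\[8pt]
\Big\Downarrow&&\Big\Downarrow\\[8pt]
X\text{ contains a copy of }\ell_1
&\Longleftrightarrow&
X\xrightarrow{\ \ \ \text{linear quotient}\ \ \ }C(\Delta)\\[8pt]
\Big\Downarrow&&\Big\Downarrow\\[8pt]
X^*\text{ is nonseparable}
&\Longleftrightarrow&
X\xrightarrow{\ \text{Lipschitz quotient}\ }C(\Delta)
\end{array}
\]

The middle row is due to Pe\l czy\'nski~\cite{P} and the top row to
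Dilworth, Girardi and Hagler~\cite{DGH}. The systematic study of
Lipschitz quotients of Banach spaces was started by Bates, Johnson,
Lindenstrauss, Preiss and Schechtman~\cite{BJLPS}, who showed that such
quotients preserve both superreflexivity and separability of the dual.
In 2002 the last four authors~\cite{JLPS} proved that a separable space
which contains $\ell_1$ has every separable Banach space as a Lipschitz
quotient. These theorems leave undecided the separable spaces which have
a nonseparable dual but contain no copy of~$\ell_1$, such as those of
James~\cite{J2} and of Lindenstrauss and Stegall~\cite{LS}. To our
knowledge it has remained open whether even one such space has $\ell_1$
as a Lipschitz quotient. Equivalently, can a Lipschitz quotient of a
separable space contain $\ell_1$ when the space itself does not?

Theorem~\ref{th:main} shows that \emph{every} separable space with a
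nonseparable dual has all separable Banach spaces as Lipschitz
quotients, with an absolute bound on the constants. Thus the obstruction
found in~\cite{BJLPS} is the only one. It follows that Lipschitz
quotients do not preserve type. In fact, a nontrivial superproperty
which they preserve must imply superreflexivity
(Corollary~\ref{cor:super}).

Our first step has a parallel in~\cite{DGH}. There the quotient
mapping in the top row is detected by a weak-star dense-in-itself set of
functionals which is isometrically an $\ell_1$-basis (one implication
being Rosenthal's~\cite{R}), and arbitrarily small errors are removed by
perturbing to an exact configuration. We also use a dense-in-itself set,
ask only that it be separated in norm, and perturb it to obtain exact
biorthogonality relations. From~\cite{JLPS} we take the plan of
attaching rays to a dense sequence of points of $X$ and sending them
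along paths in the target. The new step is Lemma~\ref{lem:heights},
which fits these rays into one Lipschitz mapping without the help
of~$\ell_1$.

\section{Notation and Terminology}\label{S:notation}

Banach spaces are real and metric spaces are nonempty. We write $B(X)$
for the closed unit ball of a Banach space $X$ and $[A]$ for the closed
linear span of $A\subset X$.

Let $(Y,d)$ be a metric space. A Lipschitz surjection $F\colon X\to Y$
is a \emph{Lipschitz quotient mapping} if there is a constant $L$ such
that
\[
\dist\bigl(x,F^{-1}(y)\bigr)\le L\,d\bigl(F(x),y\bigr)
\qquad(x\in X,\ y\in Y).
\]
This says that $F$ maps the open ball of radius $r$ about $x$ onto a set
containing the open ball of radius $r/L$ about $F(x)$. The least such
$L$ is $\coLip(F)$, and $Y$ is called a \emph{Lipschitz quotient}
of~$X$. We call $Y$ a \emph{length space} if the distance between two
points is always the infimum of the lengths of the paths joining them.

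A set $\Gamma\subset X^*$ is \emph{$\theta$-separated} if distinct
members of $\Gamma$ are at distance at least $\theta$, and
\emph{separated} if this holds for some $\theta>0$. It is
\emph{weak-star dense-in-itself} if each weak-star open set which meets
$\Gamma$ does so in an infinite set.

A nonempty set $S\subset B(X^*)$ is \emph{$K$-splitting} if, whenever
$f\in S$ and $E\subset X$ and $N\subset X^*$ are finite-dimensional
subspaces, there are $f'\in S$ and $u\in X$ with
\[
f'|_E=f|_E,\qquad f'(u)=1,\qquad \|u\|\le K,\qquad
g(u)=0\ \text{ for all }g\in N.
\]
Necessarily $K\ge1$. For the remaining Banach space terminology we refer
to~\cite{LT} and~\cite{BL}.

\section{Main Result}\label{S:main}

\begin{theorem}\label{th:main}
Let $X$ be a separable Banach space. Then conditions {\rm(a)--(g)} are
equivalent.
\begin{enumerate}
\item[\rm(a)] $X^*$ is nonseparable.
\item[\rm(b)] $B(X^*)$ contains a nonempty separated set which is
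weak-star dense-in-itself.
\item[\rm(c)] $B(X^*)$ contains a $K$-splitting set for some $K$.
\item[\rm(d)] Every separable complete length space is a Lipschitz
quotient of~$X$.
\item[\rm(e)] Every separable Banach space is a Lipschitz quotient
of~$X$.
\item[\rm(f)] $\ell_1$ is a Lipschitz quotient of $X$.
\item[\rm(g)] $C(\Delta)$ is a Lipschitz quotient of $X$.
\end{enumerate}
When they hold, the mappings in {\rm(d)--(g)} may be chosen with
\[
\Lip(F)\,\coLip(F)\le 5\cdot10^5 .
\]
\end{theorem}

The equivalence of (a) and (b) is classical (cf.~\cite{NP,S}). The proof
of the theorem rests on three lemmas and one known fact. The first lemma
is the perturbation step.

\begin{lemma}\label{lem:split}
If $B(X^*)$ contains a nonempty $\theta$-separated set $\Gamma$ which is
weak-star dense-in-itself, then it contains an $(8/\theta)$-splitting
set.
\end{lemma}

\begin{proof}
Put
\[
S=\{f\in X^*\colon \dist(2f,\Gamma)<1\}\subset B(X^*).
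\]
Let $f\in S$ and finite-dimensional subspaces $E\subset X$ and
$N\subset X^*$ be given. Write $2f=\varphi+w$ with $\varphi\in\Gamma$
and $\|w\|<1$. Enlarging $N$, we may suppose that $w\in N$. Fix
$0<\eta<\min\{1-\|w\|,\theta/12\}$.

Infinitely many $\psi\in\Gamma$ satisfy $\|(\psi-\varphi)|_E\|<\eta$.
Only finitely many $\psi\in\Gamma$ satisfy $\dist(\psi,N)\le\theta/3$,
because nearest points to them in $N$ form a bounded
$(\theta/3)$-separated family. So we may choose $\psi\in\Gamma$ with
\[
\|(\psi-\varphi)|_E\|<\eta\qquad\text{and}\qquad
\dist(\psi,N)>\theta/3 .
\]
Let $w'\in X^*$ be a norm-preserving extension of $(\varphi-\psi)|_E$
and put $f'=\frac12(\psi+w+w')$. Then $f'|_E=f|_E$, and $f'\in S$ since
$\|w+w'\|<1$. Moreover
\[
\dist(f',N)>\tfrac12\bigl(\tfrac{\theta}{3}-\tfrac{\theta}{12}\bigr)
=\tfrac{\theta}{8}.
\]
As $N$ is finite-dimensional, $\dist(f',N)$ is the norm of the
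restriction of $f'$ to $\bigcap_{g\in N}\ker g$. Hence this subspace
contains a vector $u$ with $f'(u)=1$ and $\|u\|\le8/\theta$.
\end{proof}

In the next lemma, think of a tree made of paths parametrized by height.
Path $j$ follows an earlier path $p(j)$ up to height $h_j$ and then
branches off. The number $G_j(x)$ is the height to which $x$ climbs on
path~$j$, and (H3) says that $x$ never climbs both sides of a fork.

Given integers $0\le p(j)<j$ and real numbers $h_j$ for $j\ge1$, we set
$h_0=-\infty$ and, for $k\ge0$ and $s\in\mathbb R$,
\[
P(k)=\{k,\,p(k),\,p(p(k)),\dots,0\},\qquad
e(k,s)=\max\{a\in P(k)\colon h_a<s\}.
\]

\begin{lemma}\label{lem:heights}
Suppose that $B(X^*)$ contains a $K$-splitting set $S$, let
$(x_j)_{j\ge1}$ be a sequence in $X$, and put $\alpha=1/(88K)$. There
are integers $0\le p(j)<j$, real numbers $h_j$ and vectors $v_j$ with
$\|v_j\|\le2K$ $(j\ge1)$, and functions $G_j\colon X\to\mathbb R$
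$(j\ge0)$, with the following properties.
\begin{enumerate}
\item[\rm(H1)] Each $G_j$ is $7$-Lipschitz, and $H=\sup_jG_j$ is finite
everywhere.
\item[\rm(H2)] $H(x_j+tv_j)=G_j(x_j+tv_j)=h_j+\alpha t$ for $j\ge1$ and
$t\ge0$.
\item[\rm(H3)] If $G_j(x)\ge s$ and $G_k(x)\ge s$, then
$e(j,s)=e(k,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall have $G_j=A_j-Q$, where $Q$ is a single convex function which
increases along every ray $x_j+tv_j$. Subtracting $Q$ pushes all the
earlier functions down along this ray, and a linear correction pushes
$G_j$ up. The corrections telescope, which keeps the Lipschitz constants
bounded. Put $\beta=1/(4K)$, so that $\alpha=\beta/22$.

\smallskip\noindent\emph{The construction.}
Choose $f_0=g_0\in S$ and let $A_0=0$. Let $j\ge1$, and suppose that we
have $f_i,g_i\in S$ and $A_i\colon X\to\mathbb R$ for $0\le i<j$, and
$v_i\in X$ for $1\le i<j$. Choose $p(j),r(j)<j$ such that
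\[
A_{p(j)}(x_j)=\max_{i<j}A_i(x_j),\qquad
g_{r(j)}(x_j)=\max_{i<j}g_i(x_j),
\]
and set
\[
h_j=A_{p(j)}(x_j)-g_{r(j)}(x_j),\qquad
E_j=[x_1,\dots,x_j,v_1,\dots,v_{j-1}].
\]
There are $f_j,g_j\in S$ and $v_j\in X$ with $\|v_j\|\le2K$ such that
\begin{gather}
f_j=f_{p(j)}\quad\text{and}\quad g_j=g_{r(j)}\qquad\text{on }E_j,
\label{eq:old}\\
f_j(v_j)=g_j(v_j)=1,\qquad f_i(v_j)=g_i(v_j)=0\quad(i<j).
\label{eq:new}
\end{gather}
Indeed, let $N=[f_i,g_i\colon i<j]$. The splitting property, applied to
$f_{p(j)}$, $E_j$ and $N$, gives a functional $f_j$ and a vector~$u$.
Applied to $g_{r(j)}$, $E_j+[u]$ and $N+[f_j]$, it gives a functional
$g_j$ and a vector~$u'$. Since $f_j(u')=0$ and $g_j(u)=g_{r(j)}(u)=0$,
we may take $v_j=u+u'$.

Next define
\[
c_j(x)=\sup_{t\ge0}\bigl(\alpha t-\beta\|x-x_j-tv_j\|\bigr).
\]
Because $\|v_j\|\ge1$ and $\alpha\le\beta$,
\begin{equation}\label{eq:cone}
c_j(x_j+tv_j)=\alpha t\qquad(t\ge0).
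\end{equation}
In particular $c_j$ is finite and $\beta$-Lipschitz. The inductive step
ends with the truncation
\begin{equation}\label{eq:A}
A_j=\min\bigl\{A_{p(j)}+2(f_j-f_{p(j)}),\ \ h_j+c_j+g_j\bigr\}.
\end{equation}
When the induction is complete, put
\[
Q=\sup_{j\ge0}g_j\qquad\text{and}\qquad G_j=A_j-Q .
\]

\smallskip\noindent\emph{Proof of} (H1).
Write $U_0=0$ and $U_b=h_b+c_b+g_b$ for $b\ge1$.
Iterating~\eqref{eq:A} gives
\begin{gather}
A_k\le A_b+2(f_k-f_b)\qquad(b\in P(k)),\label{eq:tele}\\
A_k=\min_{b\in P(k)}\bigl(U_b+2(f_k-f_b)\bigr).\label{eq:unfold}
\end{gather}
By~\eqref{eq:unfold}, $A_k$ is $6$-Lipschitz. As $Q$ is $1$-Lipschitz,
$G_k$ is $7$-Lipschitz. The functionals $f_i,g_i$ with $i\le k$ vanish
on $[v_n\colon n>k]$, so \eqref{eq:unfold} also shows that
\begin{equation}\label{eq:flat}
|A_k(x+w)-A_k(x)|\le\beta\|w\|
\qquad\bigl(x\in X,\ w\in[v_n\colon n>k]\bigr).
\end{equation}
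If $k\ge j\ge1$, then $E_j\subset E_k$, so on $E_j$ we have
$g_k=g_{r(k)}$ and $A_k\le A_{p(k)}$. Induction on $k$ now yields
\begin{equation}\label{eq:stable}
Q=\max_{i<j}g_i\quad\text{and}\quad H=\max_{i<j}G_i
\qquad\text{on }E_j .
\end{equation}
Thus $H$ is finite at $0$, and therefore everywhere. This proves (H1).
From \eqref{eq:old} and~\eqref{eq:stable} we also obtain
\begin{equation}\label{eq:apex}
Q(x_j)=g_j(x_j)\qquad\text{and}\qquad H(x_j)=G_{p(j)}(x_j)=h_j .
\end{equation}

\smallskip\noindent\emph{Proof of} (H2).
Let $x=x_j+tv_j$ with $t\ge0$. Since $x\in E_{j+1}$, it follows from
\eqref{eq:new}, \eqref{eq:stable} and \eqref{eq:apex} that
\[
Q(x)=g_j(x)=Q(x_j)+t .
\]
For $i<j$, \eqref{eq:flat} gives $|A_i(x)-A_i(x_j)|\le t/2$. Hence
\[
G_i(x)\le h_j-t/2\quad(i<j)\qquad\text{and}\qquad
G_{p(j)}(x)\ge h_j-3t/2 .
\]
As $(f_j-f_{p(j)})(x)=t$ and $\alpha\le1/2$, formulas \eqref{eq:cone}
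and~\eqref{eq:A} give
\[
G_j(x)=\min\bigl\{G_{p(j)}(x)+2t,\ h_j+\alpha t\bigr\}=h_j+\alpha t .
\]
By~\eqref{eq:stable}, $H(x)=\max_{i\le j}G_i(x)=G_j(x)$.

\smallskip\noindent\emph{Proof of} (H3).
Let $G_j(x)\ge s$ and $G_k(x)\ge s$, and put $a=e(j,s)$. It suffices to
show that $a\in P(k)$. For then $e(j,s)\le e(k,s)$, and the reverse
inequality follows by symmetry. Suppose, then, that $a\notin P(k)$. In
particular $a\ge1$.

List the members of $P(j)$ from $a$ onwards as $a=j_0<j_1<\dots<j_m=j$,
so that $p(j_{l+1})=j_l$. Put
\[
\xi_l=x_{j_l},\quad s_l=h_{j_l}\quad(0\le l\le m),\qquad
\xi_{m+1}=x,\quad s_{m+1}=s .
\]
We have $G_{j_l}(\xi_{l+1})\ge s_{l+1}$, by~\eqref{eq:apex} when $l<m$
and by assumption when $l=m$. Also $G_{j_l}\le s_l+c_{j_l}$,
by~\eqref{eq:A} and the inequality $g_{j_l}\le Q$. Therefore
\[
\sum_{l=0}^m c_{j_l}(\xi_{l+1})\ \ge\ \sum_{l=0}^m(s_{l+1}-s_l)
\ =\ s-h_a\ >\ 0 .
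\]
By the definition of the functions $c_{j_l}$, we may write
\[
\xi_{l+1}=\xi_l+t_lv_{j_l}+z_l\qquad(0\le l\le m),
\]
where $t_l\ge0$ and the sums $\tau=\sum_lt_l$ and $\zeta=\sum_l\|z_l\|$
satisfy $\alpha\tau-\beta\zeta>0$. That is,
\begin{equation}\label{eq:narrow}
22\,\zeta<\tau .
\end{equation}
With $w=\sum_lt_lv_{j_l}$ and $z=\sum_lz_l$ we have
\[
x=x_a+w+z,\qquad \beta\|w\|\le\tau/2,\qquad \|z\|\le\zeta .
\]

We first estimate $Q(x)$ from below. By \eqref{eq:new}
and~\eqref{eq:apex},
\[
Q(\xi_{l+1})\ge g_{j_l}(\xi_{l+1})\ge Q(\xi_l)+t_l-\|z_l\| .
\]
Summing over $l$ gives
\begin{equation}\label{eq:Qup}
Q(x)\ge Q(x_a)+\tau-\zeta .
\end{equation}

We next estimate $A_k(x)$ from above. Let $b$ be the largest member of
$P(k)$ which is smaller than~$a$. Each $i\in P(k)$ with $i>b$ satisfies
$i>a$, so $f_i(x_a)=f_{p(i)}(x_a)$ by~\eqref{eq:old}. Thus
$f_k(x_a)=f_b(x_a)$. Now let $n$ be one of $j_0,\dots,j_m$. Since
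$a\in P(n)$ and $a\notin P(k)$, we have $n\notin P(k)$. So for each
$i\in P(k)$, either $i<n$ and $f_i(v_n)=0$ by~\eqref{eq:new}, or $i>n$
and $f_i(v_n)=f_{p(i)}(v_n)$ by~\eqref{eq:old}. By induction along
$P(k)$, every such $f_i$ vanishes at $v_n$. Hence $f_k(w)=f_b(w)=0$, and
\[
(f_k-f_b)(x)=(f_k-f_b)(z)\le2\zeta .
\]
Using \eqref{eq:tele}, the Lipschitz bound for $A_b$, and
\eqref{eq:flat} in turn, we get
\begin{equation}\label{eq:Adown}
A_k(x)\le A_b(x)+4\zeta\le A_b(x_a+w)+10\zeta
\le A_b(x_a)+\tfrac{\tau}{2}+10\zeta .
\end{equation}

Subtract \eqref{eq:Qup} from~\eqref{eq:Adown}. By \eqref{eq:narrow}
and~\eqref{eq:apex},
\[
G_k(x)\le G_b(x_a)-\tfrac{\tau}{2}+11\zeta<G_b(x_a)\le h_a<s ,
\]
which contradicts $G_k(x)\ge s$.
\end{proof}

\begin{lemma}\label{lem:map}
Let $X$ be separable and suppose that $B(X^*)$ contains a $K$-splitting
set. For each separable complete length space $(Y,d)$ there is a
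Lipschitz quotient mapping $F\colon X\to Y$ with $\Lip(F)\le14$ and
$\coLip(F)\le352K^2$.
\end{lemma}

\begin{proof}
Let $(x_j,y_j)_{j\ge1}$ be dense in $X\times Y$ and apply
Lemma~\ref{lem:heights} to $(x_j)$. We define $1$-Lipschitz paths
$\gamma_j\colon\mathbb R\to Y$ inductively. Let $\gamma_0$ be constant.
For $j\ge1$, put $d_j=d(\gamma_{p(j)}(h_j),y_j)$. Since $Y$ is a length
space, there is a $1$-Lipschitz path $\gamma_j$ with
\[
\gamma_j=\gamma_{p(j)}\ \text{ on }(-\infty,h_j]
\qquad\text{and}\qquad\gamma_j(h_j+2d_j)=y_j .
\]
Every $i\in P(k)$ with $i>e(k,s)$ satisfies $h_i\ge s$, so
$\gamma_k(s)=\gamma_{e(k,s)}(s)$. Hence, by (H3),
\[
\gamma_j(s)=\gamma_k(s)\qquad\text{whenever}\quad
s\le\min\{G_j(x),G_k(x)\}.
\]
For fixed $x$, the restrictions of the paths $\gamma_j$ to the
half-lines $(-\infty,G_j(x)]$ therefore combine into one $1$-Lipschitz
path. As $Y$ is complete, this path has a unique continuous extension to
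$(-\infty,H(x)]$. Let $F(x)$ be its value at $H(x)$. Then
\begin{equation}\label{eq:F}
d\bigl(F(x),\gamma_j(G_j(x))\bigr)\le H(x)-G_j(x)
\qquad(x\in X,\ j\ge0).
\end{equation}

To estimate $\Lip(F)$, let $x,x'\in X$, labelled so that
$H(x')\le H(x)$. By \eqref{eq:F} and (H1), for each $j$,
\begin{align*}
d(F(x),F(x'))
&\le\bigl(H(x)-G_j(x)\bigr)+7\|x-x'\|+\bigl(H(x')-G_j(x')\bigr)\\
&\le2\bigl(H(x)-G_j(x)\bigr)+14\|x-x'\| .
\end{align*}
Taking the infimum over $j$ gives $\Lip(F)\le14$.

To estimate $\coLip(F)$, put $L=4K/\alpha=352K^2$. By (H2)
and~\eqref{eq:F},
\[
F(x_j+tv_j)=\gamma_j(h_j+\alpha t)\qquad(t\ge0).
\]
So $d_j=d(F(x_j),y_j)$, and the point $x_j'=x_j+(2d_j/\alpha)v_j$
satisfies
\[
F(x_j')=y_j\qquad\text{and}\qquad\|x_j'-x_j\|\le L\,d(F(x_j),y_j).
\]
The pairs $(x_j,y_j)$ are dense and $F$ is continuous. Hence, for all
$x\in X$, $y\in Y$ and $\delta>0$, there is $x'\in X$ with
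\[
d(F(x'),y)\le\delta\qquad\text{and}\qquad
\|x'-x\|\le L\,d(F(x),y)+\delta .
\]
Fix $x$, $y$ and $\e>0$. Starting at $x$, apply this statement
repeatedly, with the same $y$ and with $\delta=2^{-n}\e$ at the $n$th
step. The lengths of the steps add up to at most $L\,d(F(x),y)+(L+1)\e$,
and the points converge to a member of $F^{-1}(y)$. Thus $F$ is onto and
$\coLip(F)\le L$.
\end{proof}

\begin{fact}\label{fact:asplund}
{\rm(\cite{BJLPS}; see also \cite[Section~3.8]{BL})}
If $X^*$ is separable and the Banach space $Y$ is a Lipschitz quotient
of $X$, then $Y^*$ is separable.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume (a). Riesz's lemma and transfinite induction give an uncountable
$(4/5)$-separated set $\Gamma_0\subset B(X^*)$. Since $X$ is separable,
the weak-star topology of $B(X^*)$ has a countable base. Remove from
$\Gamma_0$ all the basic open sets which meet $\Gamma_0$ in a countable
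set. Only countably many points are lost, and the remaining set is
weak-star dense-in-itself. So (b) holds with $\theta=4/5$.

Lemma~\ref{lem:split} shows that (b) implies (c), and
Lemma~\ref{lem:map} shows that (c) implies~(d). Banach spaces are
complete length spaces, so (d) implies (e), which contains (f) and (g)
as special cases. Both $\ell_1$ and $C(\Delta)$ have nonseparable duals,
so each of (f) and (g) implies (a) by Fact~\ref{fact:asplund}.

Finally, $\theta=4/5$ gives $K=10$ in Lemma~\ref{lem:split}, and
$14\cdot352\cdot10^2<5\cdot10^5$.
\end{proof}

\begin{remark}
We have not tried to optimize the constant. When $X$ contains $\ell_1$
and the target is a Banach space, it can be replaced by $1+\e$
\cite{JLPS}.
\end{remark}

\begin{remark}
For $X$ satisfying (a), the theorem identifies all the complete metric
spaces which are Lipschitz quotients of $X$. They are the separable ones
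in which any two points are joined by a path of length at most a fixed
multiple of their distance. Indeed, such a space is bi-Lipschitz
equivalent to a complete length space by way of its path metric.
Conversely, in a Lipschitz quotient of $X$ the images of line segments
supply the required paths.
\end{remark}

\begin{remark}
A Banach space is an Asplund space when all its separable subspaces have
separable duals. By Theorem~\ref{th:main}, this happens exactly when no
separable subspace has $\ell_1$ as a Lipschitz quotient. By composition,
(d) holds for each space, separable or not, which has a separable linear
quotient with nonseparable dual. We do not know whether (d) holds for
every nonseparable space which is not an Asplund space.
\end{remark}

The James tree space $JT$ and Hagler's space $JH$ are separable and have
nonseparable duals. Every closed infinite-dimensional subspace of $JT$
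contains $\ell_2$ \cite{J2}, and every closed infinite-dimensional
subspace of $JH$ contains $c_0$~\cite{H}. Either space therefore answers
the question in the Introduction.

\begin{corollary}
Every separable Banach space is a Lipschitz quotient of $JT$ and of
$JH$, although neither of them contains a copy of $\ell_1$.
\end{corollary}

We close with the consequences for local properties. The class of
superreflexive spaces is closed under finite representability and,
by~\cite{BJLPS}, under Lipschitz quotients. It turns out to be the
largest nontrivial class with both properties.

\begin{corollary}\label{cor:super}
If $X$ is not superreflexive, then some separable space $Z$, finitely
representable in $X$, has every separable Banach space as a Lipschitz
quotient. Consequently, a class of Banach spaces which is closed under
finite representability and under Lipschitz quotients either consists of
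superreflexive spaces or contains every Banach space.
\end{corollary}

\begin{proof}
By James's criterion~\cite{J1}, for each $n$ there are
$x^n_1,\dots,x^n_n\in B(X)$ and $f^n_1,\dots,f^n_n\in B(X^*)$ such that
$f^n_i(x^n_k)$ equals $1/2$ for $i\le k$ and $0$ for $i>k$. Let
$X_{\mathcal U}$ be the ultrapower of $X$ along a free ultrafilter on
$\mathbb N$. For $0<t<1$, the sequences $(x^n_{\lceil tn\rceil})_n$ and
$(f^n_{\lceil tn\rceil})_n$ define elements $z_t\in B(X_{\mathcal U})$
and $\varphi_t\in B((X_{\mathcal U})^*)$. We have $\varphi_s(z_t)=1/2$
for $s<t$ and $\varphi_s(z_t)=0$ for $s>t$. The space
\[
Z=[z_t\colon t\in(0,1)\cap\mathbb Q]
\]
is separable and finitely representable in $X$. The restrictions
$\varphi_s|_Z$, $0<s<1$, are $(1/2)$-separated, so $Z^*$ is nonseparable
and Theorem~\ref{th:main} applies.

If a class as in the statement contains $X$, then it contains $Z$, hence
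$c_0$, and every Banach space is finitely representable in~$c_0$.
\end{proof}

James~\cite{J3} constructed a nonreflexive space of type~$2$, and type
passes to finitely representable spaces. Corollary~\ref{cor:super},
applied to his space, gives our last result.

\begin{corollary}
There is a separable Banach space of type $2$ which has every separable
Banach space, and in particular $\ell_1$ and $c_0$, as a Lipschitz
quotient.
\end{corollary}

\end{document}
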